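\documentclass[11pt,leqno]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}

\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\sech}{sech}
\def\eps{\varepsilon}
\def\xR{\mathbf{R}}
\def\xC{\mathbf{C}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cR{\mathcal{R}}
\def\bD{\mathbf{D}}
\def\se{\mathsf{e}}
\def\sd{\mathsf{d}}
\def\sn{\mathsf{n}}
\def\sP{\mathsf{P}}
\def\vo{\varphi^{\circ}}
\def\po{p^{\circ}}
\def\ang#1{\langle #1\rangle}
\numberwithin{equation}{section}

\title{Soliton resolution for water waves with strong surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

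\begin{document}

\begin{abstract}
We describe the large time behavior of two dimensional gravity-capillary waves over a flat bottom, for Bond numbers larger than $1/3$. The only size condition is that the conserved energy be small. We first establish a smoothing estimate along subsonic lines, which is global in time and holds in the optimal range of speeds. We then prove that every global solution splits into finitely many exact solitary waves and a remainder tending to zero, in a region which fills the sound cone up to a thin layer. The data need not be localized or close to solitary waves, and no bound is assumed on the slope or on any norm above the energy.
\end{abstract}

\maketitle

\section{Introduction}

A layer of perfect fluid occupies the domain $\Omega_t=\{(x,y)\in\xR^2:\ -1<y<\eta(t,x)\}$. Its velocity is the gradient of a harmonic function $\phi$ such that $\phi_y=0$ on the bottom. Let $\psi$ be the trace of $\phi$ on the free surface, and write $\ang{z}=\sqrt{1+z^2}$. In units where gravity and depth equal $1$, the water waves system takes Zakharov's form
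\begin{equation}\label{WW}
\partial_t\eta=G(\phi),\qquad
\partial_t\psi+\eta+N(\phi)=\beta\,\partial_x\Big(\frac{\eta_x}{\ang{\eta_x}}\Big),
\end{equation}
where $\beta$ is the Bond number and
$$
G(\phi)=(\phi_y-\eta_x\phi_x)\big|_{y=\eta},\qquad
N(\phi)=\big(\tfrac12|\nabla\phi|^2-\phi_y\,G(\phi)\big)\big|_{y=\eta}.
$$

\subsection{Assumptions}
We suppose throughout that the surface tension is strong, that is
$$
\gamma:=\tfrac12\big(\beta-\tfrac13\big)>0 .
$$
All linear waves then travel faster than the long wave speed $1$, which we call the sound speed. By a solution on an interval $I$ we mean a solution of \eqref{WW} such that $\inf_x\eta>-1$ and $(\eta,\psi_x)\in C^0(I,H^{s+\frac12}(\xR)\times H^{s-1}(\xR))$ for some $s>5/2$. This is the regularity of the Cauchy theory in \cite{ABZ1}. It serves only to justify integrations by parts. Our estimates involve nothing but the conserved energy
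$$
E=\frac12\iint_{\Omega_t}|\nabla\phi|^2\,dy\,dx+\frac12\int\eta^2\,dx+\beta\int(\ang{\eta_x}-1)\,dx .
$$

\subsection{Main results}
On bounded time intervals the dispersive properties of \eqref{WW} are well understood. The smoothing effect and the Strichartz estimates are due to Christianson--Hur--Staffilani \cite{CHS} and Alazard--Burq--Zuily \cite{ABZ1,ABZ2}; see Nguyen \cite{Ng} and Ai \cite{Ai} for applications to the Cauchy problem. The constants in these estimates depend on high Sobolev norms of the solution. Decay for all times is known for small localized data in infinite depth without gravity (Ifrim--Tataru \cite{IT}, Ionescu--Pusateri \cite{IP}).

For the system \eqref{WW} the Strichartz estimates cannot be global in time. Indeed Amick and Kirchg\"assner \cite{AK} constructed solitary waves $(\zeta_c(x-ct),\Phi_c(x-ct,y))$ of arbitrarily small energy, for all speeds $|c|<1$ close to $\pm1$. Our purpose is to show that, below the sound speed, these waves are the only obstruction to dispersion. Given functions $r$ on $\xR$ and $\varphi$ on $\Omega_t$, we set
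$$
\cE[r,\varphi]=r^2+\frac{r_x^2}{\ang{r_x}}+\int_{-1}^{\eta}|\nabla\varphi|^2\,dy ,
$$
so that $\cE[\eta,\phi]$ is comparable to the density of energy.

\begin{theo}\label{T1}
There exists $C=C(\beta)$ with the following property. Let $|v|<1$ and consider a solution, on any interval $I$, such that $CE\le(1-|v|)^{3/2}$. Then
$$
\sup_{x_0\in\xR}\int_I\int_{|x-x_0-vt|\le(1-|v|)^{-1/2}}\cE[\eta,\phi]\,dx\,dt\le\frac{CE}{(1-|v|)^{3/2}} .
$$
\end{theo}

The potentials $\Phi_c$ extend harmonically to the strip $|y|\le1$ (Lemma \ref{sol}), so the following statement makes sense.

\begin{theo}\label{T2}
For every $\delta>0$ there exists $E_0=E_0(\beta,\delta)>0$ with the following property. Consider a solution on $[0,+\infty)$ with $E\le E_0$, and set
$$
\mathcal C_t=\{x\in\xR:\ |x|\le(1-\delta E^{2/3})\,t\}.
$$
Then there exist an integer $n\ge0$, speeds $c_1,\dots,c_n\in(-1,1)$ and $C^1$ functions $x_1,\dots,x_n$, with
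$$
x_j(t)/t\to c_j,\qquad |x_i(t)-x_j(t)|\to+\infty\quad(i\ne j),
$$
such that the remainders
$$
r=\eta-\sum_{j=1}^n\zeta_{c_j}(x-x_j(t)),\qquad \varphi=\phi-\sum_{j=1}^n\Phi_{c_j}(x-x_j(t),y)
$$
satisfy
\begin{equation}\label{main}
\lim_{T\to+\infty}\ \sup_{x_0\in\xR}\int_T^{+\infty}\int_{\mathcal C_t\cap[x_0,x_0+1]}\cE[r,\varphi]\,dx\,dt=0 .
\end{equation}
Moreover, for $2<q<+\infty$,
\begin{equation}\label{main2}
\lim_{T\to+\infty}\frac1T\int_T^{2T}\int_{\mathcal C_t}\cE[r,\varphi]\,dx\,dt=0,\qquad
\lim_{t\to+\infty}\|r(t)\|_{L^q(\mathcal C_t)}=0 .
\end{equation}
\end{theo}

\begin{rema}
$(i)$ Global Morawetz inequalities for water waves were first obtained by Alazard--Ifrim--Tataru \cite{AIT1,AIT2}. They concern small Bond numbers, and the solution is assumed to stay small for all times in a norm which controls the slope. In Theorem \ref{T1} the smallness condition can be checked on the initial data.

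$(ii)$ The condition on $E$ in Theorem \ref{T1} is optimal up to the constant, since the solitary wave of speed $v$ has energy comparable to $(1-|v|)^{3/2}$.

$(iii)$ For the solitary waves of \eqref{WW}, conditional orbital stability is due to Mielke \cite{Mi} (see also Buffoni \cite{Bu}), and multi-solitons were constructed by Ming--Rousset--Tzvetkov \cite{MRT}. Without surface tension, linear asymptotic stability was proved by Pego--Sun \cite{PS}. For the Korteweg--de Vries equation, the emergence of solitons from general data follows from inverse scattering (Eckhaus--Schuur \cite{ES}), but this equation approximates \eqref{WW} only for a finite time \cite{SW}. We know of no earlier resolution theorem for water waves with surface tension.

$(iv)$ We do not prove global existence, which is open for general small data. Theorem \ref{T2} is thus an alternative, valid for all data of small energy: either the solution leaves the class of smooth graphs in finite time, or it resolves into solitary waves. Its Sobolev norms are allowed to grow at any rate.

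$(v)$ All solitary waves of the above family with energy between $C\delta^{3/2}E$ and $E$ travel inside $\mathcal C_t$. The speeds $c_j$ need not be distinct. We say nothing about the layer between $\mathcal C_t$ and the sound cone, and our proof does not make $E_0$ independent of $\delta$.
\end{rema}

\subsection{Strategy of the proofs}
As in \cite{AIT1,AIT2} we start from the local conservation of momentum. We correct it by the high frequency part of the virial $\int\eta\psi$, a multiplier used by Alazard \cite{Al} and Alazard--Zuily \cite{AZ}. With the coefficient $3/4$, the terms of highest order in the flux are positive for every graph, however steep. This is what allows us to stay in the energy space. We prove the resulting inequality for the difference between the solution and a modulated solitary wave, with the same constants as in Kato's identity \cite{Ka} for the KdV equation.

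The solitary waves are then extracted one at a time, starting from the quiet region given by Theorem \ref{T1}. A monotonicity argument in the spirit of Martel--Merle \cite{MM} shows that, at the edge of this region, the solution is close to a KdV multi-soliton. Hence a soliton emerges there. It remains to show that it survives for ever, although it may be followed by large waves of nearly the same speed. The key point is that whatever follows it can only make it grow, through a force which dominates the radiation produced. Together with the linear theory of Pego--Weinstein \cite{PW} this yields a Lyapunov functional. We apply it to a soliton whose size is almost maximal among those which ever emerge.

\section{Preliminaries}
The proofs of Lemmas \ref{sol} and \ref{rigid} below are given in the Appendix.

\subsection{Solitary waves}
We set $Q_\kappa(X)=\frac32\kappa^2\sech^2(\kappa X/2)$, so that $\int Q_\kappa^2=6\kappa^3$. We need the waves of \cite{AK} with their exact rate of decay.

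\begin{lemm}\label{sol}
For $\mu>0$ small and $c=c(\mu)=\big((1-\beta\mu^2)\frac{\tan\mu}{\mu}\big)^{1/2}$, the system \eqref{WW} has a solitary wave of speed $c$ of the form
$$
\zeta_c(x)=-\tfrac43\gamma\mu^2P_1(\mu,\mu x),\qquad
(\partial_x-i\partial_y)\Phi_c=-\tfrac43\gamma\mu^2P_2\big(\mu,\mu(x+i(y+1))\big).
$$
The functions $P_j(\mu,\xi)$ are $C^1$ in $\mu$, holomorphic in $|\IM\xi|<1/2$, real for real $\xi$, and
$$
|P_j-Q_1|\le C\mu e^{-|\xi|},\qquad|\partial_\mu P_j|\le Ce^{-3|\xi|/4}.
$$
\end{lemm}

The waves with $c<0$ are obtained by reflection.

\subsection{The KdV equation}
The functions $Q_\kappa(X-\kappa^2\tau)$ solve
\begin{equation}\label{KdV}
\partial_\tau U+\partial_X(\partial_X^2U+U^2)=0 .
\end{equation}
Recall from \cite{GGKM,DT} that a smooth and rapidly decaying $U$ is a multi-soliton exactly when $-\partial_X^2-U/3$ is reflectionless. If the eigenvalues of this operator are the numbers $-\kappa^2/4$, then as $\tau\to\pm\infty$ the solution is asymptotic in $L^2$ to the sum of the corresponding solitons $Q_\kappa(X-\kappa^2\tau-y_\kappa^\pm)$. We denote by $\kappa_{\max}$ the largest of these $\kappa$. Since $Q_\kappa^{1/2}$ is the ground state of $-\partial_X^2-Q_\kappa/3$, Rayleigh's principle gives, for any $\kappa>0$,
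\begin{equation}\label{Ray}
\int(U-Q_\kappa)Q_\kappa\,dX=0\quad\Longrightarrow\quad\kappa_{\max}\ge\kappa .
\end{equation}
The next lemma is a one-sided variant, at the $L^2$ level, of the rigidity results of Laurent--Martel \cite{LM} and Friederich \cite{Fr}.

\begin{lemm}\label{rigid}
Let $U\in L^\infty(\xR,L^2(\xR))$ be a weakly continuous solution of \eqref{KdV}. Assume that, for some $b,v>0$ and all $T$, $\sup_{\tau\le T}\|e^{b(X-v\tau)}U(\tau)\|_{L^2}<+\infty$. Then $U$ is zero or a multi-soliton, all of whose speeds $\kappa^2$ are at least $v$.
\end{lemm}

Let $\mathcal A=\partial_X(-\partial_X^2+1-2Q_1)$ act in $L^2(e^{3X/2}dX)$. By a theorem of Pego and Weinstein \cite{PW}, in the form given in \cite[Propositions 2.1 and 2.2]{MT}, its generalized kernel is spanned by $Q_1'$ and $\partial_\kappa Q_\kappa|_{\kappa=1}$, and the semigroup $e^{s\mathcal A}$ decays exponentially on the complementary spectral subspace. We use the dual statement.

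\begin{lemm}\label{PW}
Let $h$ and all its derivatives belong to $L^2(e^{-3X/2}dX)$, and let $h$ be orthogonal to $Q_1'$ and $\partial_\kappa Q_\kappa|_{\kappa=1}$. Then $h_s=e^{s\mathcal A^*}h$ and all its derivatives decay exponentially in $L^2(e^{-3X/2}dX)$ as $s\to+\infty$.
\end{lemm}

For the derivatives one applies the decay to the functions $(\mathcal A^*)^jh$ and uses the ellipticity of $\mathcal A^*$.

\section{Reductions}

\subsection{Scaling and relative unknowns}
From now on $\delta\in(0,1]$ is fixed and $E\le\eps^3$ with $\eps$ small. Constants depend only on $\beta$ and $\delta$, and $o(1)$ tends to $0$ with $\eps$, uniformly with respect to the solution and to time. We set
$$
X=\eps(t-x),\qquad\tau=\gamma\eps^3t,\qquad\lambda=\tfrac43\gamma\eps^2 .
$$
Primes and dots are derivatives in $X$ and $\tau$. Notice that a subsonic wave moves to the right in the variable $X$.

We compare the solution with a \emph{background} $(\zeta,\Phi)$. This is either zero, or the solitary wave with $\mu=\eps\kappa(\tau)$ centered at $X=Y(\tau)$. In the second case $\kappa$ and $Y$ are $C^1$ functions and $\delta/2\le\kappa^2\le4\kappa_0^2$, where $\kappa_0=\kappa_0(\beta)$ is fixed below, and we write
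\begin{gather*}
Q=Q_\kappa(X-Y),\qquad v_\kappa=\frac{1-c(\eps\kappa)}{\gamma\eps^2}=\kappa^2+O(\eps^2),\\
m=|\dot Y-v_\kappa|+|\dot\kappa|,\qquad\cR=(\dot Y-v_\kappa)Q'-\dot\kappa\,\partial_\kappa Q .
\end{gather*}
For the zero background, $Q=m=\cR=0$. By Lemma \ref{sol}, for $|y|\le1$,
\begin{equation}\label{bg}
\zeta=-\lambda Q+O(\eps^3Q),\qquad\Phi_x=-\lambda Q+O(\eps^3Q),\qquad\Phi_y=O(\eps^3Q).
\end{equation}
These relations can be differentiated in $(x,y)$, each derivative giving a factor $\eps$. We define
\begin{gather*}
r=\eta-\zeta,\qquad\varphi=\phi-\Phi,\qquad p=\varphi|_{y=\eta},\qquad u=\varphi_x|_{y=-1},\\
\vo=\varphi-\varphi|_{y=-1},\qquad\po=\vo|_{y=\eta},\\
\cD=(r-u)^2+\frac{r_x^2}{\ang{r_x}}+\int_{-1}^\eta|\nabla\vo|^2\,dy,\qquad e=u^2+\cD .
\end{gather*}
The density $\cD$ measures the distance to a long wave travelling to the right. We have $p_x=u+\po_x$, $\sup_y|\vo|\lesssim\cD^{1/2}$ and $|r_x|\lesssim\cD^{1/2}+\cD$. Since $\varphi$ extends harmonically across the bottom, interior estimates give
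$$
u(x)^2\lesssim\int_{x-1}^{x+1}\cE[r,\varphi],\qquad|\partial_x^ju(x)|^2\le C_j\int_{x-1}^{x+1}\cD\quad(j\ge1).
$$
Call \emph{weight} a positive function $\varpi$ of $X$ such that $|\varpi'|\lesssim\varpi$. Then $\int\varpi e\,dx$ is comparable to $\int\varpi\,\cE[r,\varphi]\,dx$. In particular $\int e\,dx\lesssim\eps^3$, and $\eta,r,u,u_x$ are $O(\eps^{3/2})$ in $L^\infty$.

The scaled unknowns, which will always be integrated with respect to $dX$, are
$$
U=-\frac u\lambda,\quad A=-\frac{r+p_x}{2\lambda},\quad\sd=\frac{\cD}{(\eps\lambda)^2},\quad\se=U^2+\eps^2\sd,\quad\se_1=U^2+\sd,
$$
and $\nu(X)=\|A\|_{H^{-2}(X-1,X+1)}$. \emph{A bar indicates the zero background.} We have
\begin{equation}\label{mass}
\int\se\lesssim1,\qquad\int\varpi\,U'^2\lesssim\int\varpi\,\sd,\qquad\|A-U\|_{H^{-1}(I)}^2\lesssim\eps^2\int_I\sd
\end{equation}
for every interval $I$, and $A=\bar A-Q+o(1)$ in $H^{-1}$. We fix $\kappa_0\ge1$ so that always $\int\bar U^2\le6\kappa_0^3$. By interpolation, for all $\theta>0$ and $\eps$ small, $|U(X)|\le\theta(\int_{X-2}^{X+2}\se_1)^{1/2}+C_\theta\nu(X)$. With the first bound in \eqref{mass} this gives
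\begin{equation}\label{cubic}
\int\varpi|U|^3\le\theta\int\varpi\,\se_1+C_\theta\int\varpi\,\nu\,U^2,\qquad
\int\varpi\,\se\le\theta\int\varpi\,\se_1+C_\theta\int\varpi\,\nu^2 .
\end{equation}
Since $A$ is bounded in $H^{-1}$, the quantity $\nu(X)$ is as small as we wish as soon as finitely many suitable pairings $\ang{A,h(\cdot-X)}$, $h\in C_0^\infty$, are small enough.

\subsection{The equations}
Put $B=-c\Phi_x+\frac12|\nabla\Phi|^2+y$ and
$$
F(x,r)=\int_\zeta^{\zeta+r}\Phi_x\,dy,\qquad b(x,r)=B(x,\zeta+r)-B(x,\zeta),\qquad\sigma=\frac{\eta_x}{\ang{\eta_x}}-\frac{\zeta_x}{\ang{\zeta_x}} .
$$
We write $F_x,F_r$ for the partial derivatives of $F$, and $\partial_xF$ for the total derivative. Subtracting from \eqref{WW} the equations of the solitary wave, we find
\begin{equation}\label{rel}
r_t=G(\varphi)-\partial_xF+f_1,\qquad p_t=-N(\varphi)-F_r\,p_x-b+\beta\sigma_x+f_2,
\end{equation}
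where $f_1=-(\partial_t+c\partial_x)\zeta$ and $f_2=-((\partial_t+c\partial_x)\Phi)|_{y=\eta}$. By Lemma \ref{sol}, $b=r+O(\eps^4Q|r|)$ and
\begin{equation}\label{res}
f_1=-\gamma\eps^3\lambda\,\cR+O(\eps^6mQ^{3/4}),\qquad\partial_xf_2=f_1+O(\eps^6mQ^{3/4}\ang{\eta_x}).
\end{equation}
The expansions of $b$ and $f_1$ can be differentiated like \eqref{bg}.

Double integrals are taken over $\Omega_t$. The tensor $\nabla\varphi\otimes\nabla\varphi-\frac12|\nabla\varphi|^2\,\mathrm{Id}$ is divergence free. This yields Rellich's identity: for $\xi_1=\xi_1(x)$ and $\xi_2=\xi_2(x,y)$,
\begin{multline}\label{Rel}
\int\Big[\xi_1\big(p_xG(\varphi)+\eta_xN(\varphi)\big)-\xi_2|_{y=\eta}\,N(\varphi)\Big]dx\\
=\iint\Big[\tfrac12(\partial_x\xi_1-\partial_y\xi_2)(\varphi_x^2-\varphi_y^2)+\partial_x\xi_2\,\varphi_x\varphi_y\Big]-\frac12\int\xi_2|_{y=-1}\,u^2\,dx .
\end{multline}
We also record that, for $g=g(x)$,
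\begin{equation}\label{ibp}
\iint g\,\vo_x=-\iint g_x\,\vo-\int g\,\po\eta_x\,dx .
\end{equation}

\subsection{Integrals on a rough surface}
The energy does not control $r_x$ in $L^2$. The following lemma is the substitute. We denote by $\|\cdot\|_\varpi$ the norm of $L^2(\varpi\,dx)$ or of $L^2(\varpi\,dx\,dy)$.

\begin{lemm}\label{rough}
For every weight $\varpi$ and every $h\in C^1(\overline{\Omega_t})$,
$$
\Big|\int\varpi\,h(x,\eta)\,r_x\,dx\Big|\lesssim\Big(\int\varpi\cD\,dx\Big)^{1/2}\Big(\big\|\sup_{-\eps\le y\le\eta}|h|\big\|_\varpi+\eps\|\nabla h\|_\varpi\Big).
$$
\end{lemm}

\begin{proof}
Let $\underline r(x)=\inf_z(r(z)+|x-z|)$. The set $\{\underline r<r\}$ is a union of bounded intervals $I$. On each of them the graph of $\underline r$ is a tent with slopes $\pm1$, which meets the graph of $r$ at both ends. Hence $|I|$ and $\sup_I(r-\underline r)$ are at most $\int_I|r_x|$. As $|r_x|\le\frac12+C\cD$, it follows that $\int_I|r_x|\lesssim\int_I\cD\lesssim\eps^3$. Outside these intervals, $\underline r_x=r_x\in[-1,1]$ almost everywhere. Therefore
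$$
\int\varpi\,\underline r_x^2\lesssim\int\varpi\cD,\qquad\int\varpi\,(r-\underline r)\lesssim\eps^3\int\varpi\cD .
$$
With $g(x,z)=\varpi\,h(x,\zeta+z)$, Stokes' formula gives
$$
\int g(x,r)\,r_x\,dx=\int g(x,\underline r)\,\underline r_x\,dx-\int\!\!\int_{\underline r<z<r}g_x\,dz\,dx .
$$
Since $\zeta+\underline r\ge-\eps$, we conclude by the Cauchy--Schwarz inequality.
\end{proof}

We shall mostly take for $h$ a multiple of $\vo$. If $g(x,r)$ and its derivatives of order at most two are $O(\varpi)$, we get, after an integration by parts for the second estimate,
\begin{equation}\label{rough2}
\Big|\int g\,\po r_x\,dx\Big|\lesssim\int\varpi\cD\,dx,\qquad
\Big|\int\big(g(x,r)-g(x,0)\big)\po_x\,dx\Big|\lesssim\int\varpi\sqrt{e\cD}\,dx .
\end{equation}

\begin{lemm}\label{Theta}
The function $\Theta=\beta\sigma+\po-\int_{-1}^\eta\vo\,dy$ can be written
$$
\Theta=2\gamma u_x+\partial_x\Theta_1+\Theta_2,\qquad|\Theta_1|\lesssim\cD^{1/2},\quad|\Theta_2|\lesssim\eps^{1/2}(\cD^{1/2}+|u_x|)+\cD .
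$$
\end{lemm}

\begin{proof}
We have $\sigma=u_x+\partial_x(r-u)+O(\eps\cD^{1/2}+\cD)$ and
$$
\po-\int_{-1}^\eta\vo\,dy=\int_{-1}^\eta(1+y-\eta)\varphi_y\,dy=\int_{-1}^{-\eps}(1+y)\varphi_y\,dy+O(\eps^{1/2}\cD^{1/2}).
$$
As $\varphi$ is harmonic, $\varphi_y=-(1+y)u_x-\partial_x\int_{-1}^y\vo_x$. The coefficient of $u_x$ is thus $\beta-\frac13+O(\eps)$.
\end{proof}

\subsection{The long wave equation}

\begin{prop}\label{LW}
Let $\varpi$ be a weight with $\int\varpi\lesssim1$ and let $h=h(X)$ satisfy $|h^{(j)}|\lesssim\varpi$ for $j\le3$. Then
$$
\frac{d}{d\tau}\ang{A,h}=\int(h'''+2Qh')\,U+\int h'U^2+\int h\cR+o(1)\Big(m+\Big(\int\varpi\,\se_1\Big)^{1/2}\Big).
$$
\end{prop}

\begin{proof}
We have $h_t=-h_x$ and $\int hG(\varphi)=\iint h_x\varphi_x$. By \eqref{rel} and \eqref{ibp},
\begin{multline*}
\frac{d}{dt}\int h(r+p_x)\,dx=\int h_x\big(\eta u-\po\eta_x+N(\varphi)+F+F_rp_x+b-r\big)dx\\
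+\int h_{xx}\Theta\,dx+\int h(f_1+\partial_xf_2)\,dx .
\end{multline*}
By \eqref{Rel}, $\int h_xN(\varphi)=\frac12\int h_xu^2-\iint h_{xx}\varphi_x\varphi_y$. In view of \eqref{bg}, \eqref{rough2} and Lemma \ref{Theta}, the sum of the first two integrals is
$$
\int\Big[h_x\big(\tfrac32u^2-3\lambda Qu\big)-2\gamma h_{xxx}u\Big]dx+O\Big(\int\varpi\big(\eps^4e^{1/2}+\eps^{5/2}(\cD^{1/2}+|u_x|)+\eps\sqrt{e\cD}\big)dx\Big).
$$
We conclude by scaling, using \eqref{res} and \eqref{mass}.
\end{proof}

\section{The Morawetz inequality}

\subsection{The linearized system}
For a frequency $k\ne0$, amplitudes $r,u\in\xC$ and a real number $\mathfrak a$, we put
\begin{gather*}
e_{\rm p}=\tfrac12(1+\beta k^2)|r|^2,\qquad e_{\rm k}=\frac{\sinh2k}{4k}|u|^2,\qquad\cD^\flat=|r-u|^2+\min(k^2,1)(e_{\rm p}+e_{\rm k}),\\
\cG^\flat=\tfrac12(1+3\beta k^2)|r|^2+\tfrac12|u|^2-\cosh k\,\RE(r\overline{u})+2\mathfrak a\,(e_{\rm k}-e_{\rm p}).
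\end{gather*}

\begin{lemm}\label{symb}
There exists an even function $K\in C_0^\infty(\xR)$, with integral one, such that the following holds for $\mathfrak a=\frac34(1-\widehat K(k))^2$. For every $\theta>0$ there exist $c_\theta,t_\theta>0$ such that, for all $k\ne0$,
$$
\cG^\flat\ge(3\gamma-\theta)\,e^{-2t_\theta k^2}k^2|u|^2+c_\theta\cD^\flat .
$$
\end{lemm}

\begin{proof}
Let $n_1=\frac{1+3\beta k^2}{1+\beta k^2}$, $n_2=\frac{2k}{\sinh2k}$ and $c_{\rm ph}^2=(1+\beta k^2)\frac{\tanh k}{k}$. Then
$$
\cG^\flat\ge(n_1-2\mathfrak a)e_{\rm p}+(n_2+2\mathfrak a)e_{\rm k}-2c_{\rm ph}^{-1}\sqrt{e_{\rm p}e_{\rm k}} .
$$
We have $c_{\rm ph}>1$, because $k\coth k\le1+k^2/3$. Comparing Taylor coefficients we see that $(3-k^2)\frac{\sinh2k}{2k}\le3+k^2$, whence $n_1+n_2\ge\frac{3+3k^2}{3+k^2}+\frac{3-k^2}{3+k^2}=2$. So $\cG^\flat$ is positive definite for $\mathfrak a=\mathfrak a_*:=(n_1-n_2)/4\in(0,\frac34)$.

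As $|k|\to\infty$ we have $\mathfrak a_*\to\frac34$ and $c_{\rm ph}\to\infty$. Hence $\cG^\flat\gtrsim\cD^\flat$ for large $|k|$ and $\mathfrak a_*\le\mathfrak a\le\frac34$. As $k\to0$ we have $\mathfrak a_*=O(k^2)$, and for any $\mathfrak a=O(k^2)$,
\begin{equation}\label{lowk}
\cG^\flat=\tfrac12|r-u|^2+3\gamma k^2|u|^2+O(|k|)\,\cD^\flat .
\end{equation}
We can therefore find a smooth even function $H_0$, equal to $0$ near the origin and to $1$ near infinity, such that $\cG^\flat\gtrsim\cD^\flat$ for all $k$ when $\mathfrak a=\frac34H_0^2$. This inequality survives a change of $\mathfrak a$ which is small compared with $\min(k^2,1)$. So it holds for $K$ as in the statement, if $\widehat K$ is close enough to $1-H_0$ in the Schwartz class. The lemma follows, from \eqref{lowk} for small $k$ and by taking $t_\theta$ large for the other frequencies.
\end{proof}

\subsection{Statement}
Let $Hf=f-K*f$, the convolution being in $x$. For $\chi=\chi(X)$ we set
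$$
M[\chi]=\int\chi\,r\,p_x\,dx+\frac34\int\chi_x\,Hr\,Hp\,dx,\qquad\cM[\chi]=\eps\lambda^{-2}M[\chi].
$$
The function $Hr$ is the convolution of $r_x$ with a bounded, compactly supported kernel. As $K$ is even, $Hp-H\po$ is such a convolution of $u_x$. Hence $\|Hr\|_\varpi^2+\|Hp\|_\varpi^2\lesssim\int\varpi\cD\,dx$. With \eqref{rough2} we obtain
\begin{equation}\label{Mg}
\cM[g]=\int g\,U^2+O\Big(\eps\int\varpi\sqrt{\se\,\sd}\Big)=O\Big(\int\varpi\,\se\Big)\qquad\text{if }|g|+|g'|\le\varpi .
\end{equation}

\begin{prop}\label{Mor}
Let $\chi=\chi(X)$ be bounded. Assume that $w=\chi'$ vanishes identically, or that $w>0$ and $\alpha=w'/(2w)$ satisfies $|\alpha|+|\alpha'|\lesssim1$. For every $\theta>0$ there exists $c_\theta>0$ such that, for $\eps$ small,
\begin{multline*}
\frac{d}{d\tau}\cM[\chi]\le-c_\theta\int w\,\sd+\int(\alpha^2-\alpha'+\theta)\,w\,U^2+C\int w|U|^3+2\int(wQ-\chi Q')U^2\\
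+2\ang{A,\chi\cR}+o(1)\,\|\chi\|_{L^\infty}\Big(\int Q\,\se\Big)^{1/2}\Big(m+\Big(\int Q\,\se_1\Big)^{1/2}\Big).
\end{multline*}
\end{prop}

The proof takes the next three paragraphs, in which we work in the variables $(t,x)$. We differentiate $M[\chi_*]$, where $\chi_*=-\chi/\eps$, so that $\partial_x\chi_*=w=-\partial_t\chi_*$. We put $\bD=\int w\cD$, and we write $\simeq$ for equality up to
$$
o(1)\Big(\bD+\eps^2\int wu^2\Big)+O\Big(\int w|u|^3\Big)+o(1)\,\|\chi\|_{L^\infty}\int Q\big(\eps^2e+\eps\sqrt{e\cD}\big).
$$
For instance $\int w(r-u)u^2\simeq0$, since $u^2\cD^{1/2}\le|u|^3+|u|\cD$, and $\int wu\,\po\eta_x\simeq0$ by \eqref{rough2}. The source terms in \eqref{rel} contribute
$$
\int\chi_*(f_1p_x+r\,\partial_xf_2)+\frac34\int w\,(Hf_1\,Hp+Hr\,Hf_2).
$$
By \eqref{res} and \eqref{mass} this gives, after scaling, the term $2\ang{A,\chi\cR}$ and the error term containing $m$. From now on we omit $f_1$ and $f_2$.

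\subsection{The flux of momentum}
We insert \eqref{rel} in
$$
\frac{d}{dt}\int\chi_*rp_x=-\int wru+\int(wr_x+w_xr)\po+\int\chi_*r_tp_x-\int(\chi_*r)_x\,p_t .
$$
The terms containing $G$ and $N$ form the left-hand side of \eqref{Rel} for $\xi_1=\chi_*$ and $\xi_2=\chi_*\zeta_x-w(y-\zeta)$. We write $\varphi_x=u+\vo_x$, and we use \eqref{ibp} and the identity $\int_{-1}^\eta y\varphi_y\,dy=\eta\po-\int_{-1}^\eta\vo\,dy$. These terms are thus
$$
\simeq\frac12\int(w+w\zeta-\chi_*\zeta_x)u^2+\iint w\big((\vo_x)^2-\varphi_y^2-2u_x\vo\big)-\iint w_xu\,\vo .
$$
By \eqref{bg} and \eqref{rough2}, the terms containing $F$ give
$$
\int(wrF_r-\chi_*F_x)\,p_x\simeq\int(w\zeta-\chi_*\zeta_x)u^2 .
$$
With $\mathcal B(x,r)=\int_0^rb(x,z)\,dz$, the term containing $b$ gives $\int w(rb-\mathcal B)-\int\chi_*\mathcal B_x\simeq\frac12\int wr^2$. Finally, let $\Lambda=\ang{\eta_x}-\ang{\zeta_x}-r_x\zeta_x/\ang{\zeta_x}$. Then $r_x\sigma_x=\partial_x(r_x\sigma-\Lambda)+O(|\zeta_{xx}|\cD)$, so the surface tension gives
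$$
\simeq\beta\int w(2r_x\sigma-\Lambda)+\beta\int w_xr\sigma .
$$
The terms containing $w_x$ add up to $\int w_xu\,\Theta\simeq2\gamma\int w_xuu_x$, by Lemma \ref{Theta}. Altogether,
\begin{multline}\label{flux1}
\frac{d}{dt}\int\chi_*rp_x\simeq\frac32\int(w\zeta-\chi_*\zeta_x)u^2+2\gamma\int w_xuu_x\\
+\int w\Big[\tfrac12(r-u)^2+\beta(2r_x\sigma-\Lambda)+r_x\po\Big]+\iint w\big((\vo_x)^2-\varphi_y^2-2u_x\vo\big).
\end{multline}
This already proves the proposition when $w=0$.

\subsection{The corrector}
Define $g_1$ and $g_2$ by
$$
H(wHp)=w(\po+g_1),\qquad H(wHr)=w(r-g_2).
$$
The function $r-g_2$, as well as $g_1$, $\partial_xg_2$ and all their derivatives, are $O(\bD^{1/2})$ for the norm $\|\cdot\|_w$ and $O(\eps^{3/2})$ in $L^\infty$. We have
$$
\frac{d}{dt}\int w\,Hr\,Hp\simeq\int w(\po+g_1)\,r_t+\int w(r-g_2)\,p_t .
$$
The terms containing $F$ are $\simeq0$ by Lemma \ref{rough}, after an integration by parts in the one containing $\po_x$. Green's formula and \eqref{ibp} give
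$$
\int w(\po+g_1)G(\varphi)=\iint\nabla\varphi\cdot\nabla\big(w(\vo+g_1)\big)\simeq\iint w\big(|\nabla\vo|^2+\vo_x\,\partial_xg_1-u_x(\vo+g_1)\big).
$$
Next we apply \eqref{Rel} with $\xi_1=0$ and $\xi_2=w(y-\zeta-g_2)$. The terms in $u^2$ add up to $-\frac12\int w(r-g_2)u^2\simeq0$, and the terms in $w_xu$ to $\iint w_xu(\vo+y\varphi_y)=\int w_xu\,\eta\po\simeq0$. Hence
$$
-\int w(r-g_2)N(\varphi)\simeq\iint w\big(\tfrac12\varphi_y^2-\tfrac12(\vo_x)^2+u_x\vo\big).
$$
The terms containing $b$ and $\sigma$ are $\simeq-\int w(Hr)^2-\beta\int w\sigma(r_x-\partial_xg_2)$.

Up to an error $o(1)\bD$, we may replace $\sigma$ by $S=r_x/\ang{r_x}$ and $\Lambda$ by $\ang{r_x}-1$. Adding $3/4$ of the above to \eqref{flux1}, we obtain
\begin{equation}\label{flux2}
\frac{d}{dt}M[\chi_*]\simeq\cG+2\gamma\int w_xuu_x+\frac32\int(w\zeta-\chi_*\zeta_x)u^2,
\end{equation}
where $\cG=\cG_1+\cG_2$ and
\begin{align*}
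\cG_1&=\int w\Big[\tfrac12(r-u)^2+\beta\big(\tfrac14r_xS+1-\ang{r_x}^{-1}\big)\Big]+\iint w\Big[\tfrac{11}8(\vo_x)^2+\tfrac18\varphi_y^2\Big],\\
\cG_2&=\int w\Big[r_x\po+\tfrac34\beta S\,\partial_xg_2-\tfrac34(Hr)^2\Big]+\iint w\Big[\tfrac34(\vo_x\,\partial_xg_1-u_xg_1)-2u_x\vo\Big].
\end{align*}

\subsection{Coercivity}
The part $\cG_1$ is positive whatever the slope. We now compare $\cG$ with its value on a smooth function in the flat strip.

\begin{lemm}\label{coer}
For every $\theta>0$ there exist $c_\theta'>0$ and a Gaussian mollifier $J_\theta$ such that, for $\eps$ small,
$$
\cG\ge(3\gamma-\theta)\int w\,(J_\theta u_x)^2+c_\theta'\bD .
$$
\end{lemm}

\begin{proof}
Let $J=\exp(-\varsigma^2D_x^2)$, where $\varsigma>0$ will be fixed before $\eps$. Put
$$
\widetilde r=Jr,\qquad\widetilde u=Ju,\qquad\widetilde\varphi^\circ=\frac{1-\cosh((1+y)D_x)}{D_x^2}\,Ju_x,\qquad\widetilde p^{\,\circ}=\widetilde\varphi^\circ|_{y=0}.
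$$
The function $\widetilde\varphi^\circ$ is defined for all $y$ and equals $J\vo$ for $y\le-\eps$. Let $\widetilde\cG_1,\widetilde\cG_2,\widetilde\bD$ be the quadratic parts of $\cG_1,\cG_2,\bD$ evaluated on these functions. Thus we integrate over $-1<y<0$, and we replace $S$ by $\widetilde r_x$, $\frac14r_xS+1-\ang{r_x}^{-1}$ by $\frac34\widetilde r_x^{\,2}$, $g_2$ by $(1-H^2)\widetilde r$, and $g_1$ by $H^2\widetilde p-\widetilde p^{\,\circ}$, where $\widetilde p_x=\widetilde u+\widetilde p^{\,\circ}_x$.

We have $r_xS\ge S^2$ and $1-\ang{r_x}^{-1}\ge S^2/2$. Moreover $|r_x-S|\lesssim\cD$, so that $\|\widetilde r_x-JS\|_w=o(1)\bD^{1/2}$. The layer $-\eps<y<0$ contributes $o(1)\bD$ to $\widetilde\cG_1$. By Jensen's inequality, for small $c>0$,
\begin{equation}\label{G1}
\cG_1-c\bD\ge\widetilde\cG_1-c\widetilde\bD-o(1)\bD .
\end{equation}

Let us write $\mathcal O$ for $(C\varsigma^{1/2}+o(1))\bD^{1/2}$. On the strip $y<-\eps$ we have $\|(1-J)\vo\|_w\lesssim\varsigma\bD^{1/2}$. The trace inequality then gives
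$$
\big\|\sup_{-\eps\le y\le\eta}|\vo-\widetilde p^{\,\circ}|\big\|_w\le\mathcal O .
$$
By Lemma \ref{rough} we may replace $\int wr_x\po$ by $\int wr_x\widetilde p^{\,\circ}$, and then by $\int wS\widetilde p^{\,\circ}$, with an error $\mathcal O\,\bD^{1/2}$. The functions $u_x$, $Hr$, $g_1$, $\partial_xg_1$, $\partial_xg_2$ differ from their flat counterparts by $\mathcal O$ for the norm $\|\cdot\|_w$. For $Hr$ this follows from the local $L^1$ bound on $r_x$, and for the others from their smoothness and the last display. Finally $S$ may be replaced by $JS$, by letting $1-J$ act on the other factor. Hence
\begin{equation}\label{G2}
|\cG_2-\widetilde\cG_2|\le(C\varsigma^{1/2}+o(1))\bD .
\end{equation}

Every function in $\widetilde\cG_1,\widetilde\cG_2,\widetilde\bD$ is a sum of convolutions of $r-u$ and $u_x$ with kernels of Gaussian decay. These convolutions commute with $w^{1/2}$ up to $O(\eps)$. So, up to $o(1)\bD$, we may remove the weight, provided we replace $r-u$ and $u_x$ by their products with $w^{1/2}$. We can then use Plancherel's formula. At frequency $k$, the contribution of the double integral in \eqref{flux1} vanishes because $(\cosh z-1)^2-\sinh^2z+2(\cosh z-1)=0$, and the corrector contributes $2\mathfrak a(e_{\rm k}-e_{\rm p})$. Thus the symbol of $\widetilde\cG_1+\widetilde\cG_2$ is $\cG^\flat$, and that of $\widetilde\bD$ is comparable to $\cD^\flat$. By Lemma \ref{symb}, for some $c>0$ independent of $\varsigma$,
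$$
\widetilde\cG_1+\widetilde\cG_2\ge(3\gamma-\theta)\int w\,(e^{-t_\theta D_x^2}Ju_x)^2+c\widetilde\bD-o(1)\bD .
$$
We combine this with \eqref{G1} and \eqref{G2}, and choose $\varsigma$ small with respect to $c$.
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{Mor}]
Let $\alpha_*=w_x/(2w)=-\eps\alpha$. We have $(J_\theta u_x)^2\ge-2\alpha_*uJ_\theta u_x-\alpha_*^2u^2$. Since $\|J_\theta u-u\|_w\le C_\theta\bD^{1/2}$, an integration by parts shows that $\int w\alpha_*u\,(J_\theta u-u)_x\simeq0$. Up to negligible terms and to $O(\theta\eps^2\int wu^2)$, we therefore have
$$
\cG+2\gamma\int w_xuu_x\ge c_\theta'\bD-\gamma\int w\,(2\alpha_*uu_x+3\alpha_*^2u^2)=c_\theta'\bD+\gamma\eps^2\int(\alpha'-\alpha^2)\,wu^2 .
$$
We insert this in \eqref{flux2}, use \eqref{bg}, and note that $\frac{d}{d\tau}\cM[\chi]=-(\gamma\eps\lambda^2)^{-1}\frac{d}{dt}M[\chi_*]$.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}
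Let $a=\sqrt{\delta/8}$, $w_0=\frac a\pi\sech(aX)$ and $\chi_0=\int_{-\infty}^Xw_0$. The momentum to the right of a point $Y$ is
$$
\Pi(\tau,Y)=\bar\cM[\chi_0(\cdot-Y)] .
$$
By \eqref{Mg}, $|\Pi|+|\partial_Y\Pi|\lesssim E/\eps^3$. Let $V_*=1/(\gamma\eps^2)$ be the slope of the lines $x=\mathrm{const}$ in the variables $(\tau,X)$. We claim that, for $\delta/4\le v\le V_*$,
\begin{equation}\label{Pi}
(\partial_\tau+v\partial_Y)\Pi\le-c\int w_0(X-Y)(\bar\se_1+v\,\bar\se)+C\int w_0(X-Y)\,\bar\nu\,\bar U^2 .
\end{equation}
For $v\le c_0\eps^{-2}$, with $c_0$ small, this follows from Proposition \ref{Mor} with $\theta=\delta/16$, from \eqref{Mg} applied to $\partial_Y\Pi=-\bar\cM[w_0(\cdot-Y)]$, and from \eqref{cubic}. As $\bar\nu\lesssim1$, the last term of \eqref{Pi} can be absorbed when $v\ge V$, for some constant $V\ge5\kappa_0^2$. Now, at a fixed time, the left-hand side is an affine function of the physical speed $1-v/V_*$. By reversibility it is unchanged when both this speed and $\psi$ change sign. So the upper bound $-c\eps^{-2}\int w_0\bar\se$, known for $v=c_0\eps^{-2}$, holds for all $v\in[c_0\eps^{-2},2V_*-c_0\eps^{-2}]$. This proves \eqref{Pi}, and also that
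\begin{equation}\label{mono}
\Pi\text{ is nonincreasing along all lines of slope }v\in[V,2V_*-V].
\end{equation}

To prove Theorem \ref{T1} for a physical speed $v_0$, we may assume by reflection that $v_0\ge0$. Take $\delta=1$ and $\eps=\eps_1(1-v_0)^{1/2}$, with $\eps_1$ a small constant. The corresponding slope is $1/(\gamma\eps_1^2)\in[V,V_*]$. If $E\le\eps^3$, we integrate \eqref{Pi} along a line with this slope and get $\iint w_0\bar\se\,dX\,d\tau\lesssim E/\eps^3$. This is the desired estimate. \qed

\subsection{Bubbles and long wave limits}
We fix a constant $\rho>0$ so small that $C\rho\le c/2$ in \eqref{Pi}, that $2\rho<\|Q_\kappa\|_{H^{-2}(-1,1)}$ for all the values of $\kappa$ considered, and that the absorption in Step 2 of the proof of Proposition \ref{Lyap} is possible. We call \emph{bubble} a point $(\tau,X)$ where $\bar\nu\ge\rho$. We fix $R_0$ so that $\|Q_\kappa\|_{L^2(|X|\ge R_0-1)}\le\rho/4$. If $d$ is the distance from $Y$ to the bubbles at time $\tau$, then \eqref{Pi} gives
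\begin{equation}\label{Pi2}
(\partial_\tau+\tfrac\delta4\partial_Y)\Pi\le Ce^{-ad}.
\end{equation}
By Proposition \ref{LW}, for $h\in C_0^\infty$, both $\ang{\bar A,h}$ and its derivative in $\tau$ are $O((\int w_0\bar\se_1)^{1/2})$. With \eqref{Pi}, this shows that there is a constant $\rho_1>0$ such that
\begin{equation}\label{drop}
(\tau,X)\text{ is a bubble}\quad\Longrightarrow\quad\Pi(\tau-1,X-V)-\Pi(\tau,X)\ge\rho_1 .
\end{equation}

Consider now a sequence of solutions on $[0,+\infty)$ with $\eps_n\to0$, and move the origin to points $(\tau_n,X_n)$ with $\tau_n\to+\infty$. By \eqref{Pi}, $\bar\se_1$ is bounded in $L^1_{\rm loc}(\xR^2)$. By Proposition \ref{LW} and Ascoli's theorem, a subsequence of $\bar A$ converges in $C^0_{\rm loc}(\xR,H^{-2}_{\rm loc})$ to some $U_\infty$. By \eqref{mass} and interpolation,
\begin{equation}\label{lim}
\bar U\to U_\infty\ \text{ in }L^2_{\rm loc}(\xR^2),\qquad\eps^2\bar\sd\to0\ \text{ in }L^1_{\rm loc}(\xR^2).
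\end{equation}
Hence $U_\infty$ is a weakly continuous solution of \eqref{KdV} with $\|U_\infty(\tau)\|_{L^2}^2\le6\kappa_0^3$. We call it a \emph{limit at} $(\tau_n,X_n)$.

\section{The dynamics near a solitary wave}

The total momentum $\bar\cM[1]$ is conserved. Let $\sP(\kappa)$ be its value on the solitary wave. By Lemma \ref{sol}, $\sP(\kappa)=6\kappa^3+o(1)$ in $C^1$. We choose the parameters $(\kappa,Y)$ by requiring that
\begin{equation}\label{orth}
\ang{A,Q'}=0,\qquad\bar\cM[1]-\sP(\kappa)-\cM[1]=0 .
\end{equation}
The second expression equals $\eps\lambda^{-2}\int(\zeta p_x+F)\,dx=2\ang{A,Q}+o(1)(\int Q\,\se)^{1/2}$. As functions of $(\kappa,Y)$, the two expressions differ by $o(1)$ in $C^1$ from $\ang{\bar A-Q,Q'}$ and $2\ang{\bar A-Q,Q}$. We set
$$
\sn=\Big(\int Q\,\nu^2\Big)^{1/2},\qquad W_0=\int Q\,\se,\qquad W=\int Q\,\se_1 .
$$
Suppose that $W_0$ is small at some time, for some parameters. By the implicit function theorem, these can be changed by $O(W_0^{1/2})$ so that \eqref{orth} holds, and then continued as $C^1$ functions of $\tau$ as long as $\sn$ stays small. We say that the solution is \emph{in the tube} when \eqref{orth} holds, $\frac35\delta\le\kappa^2\le3\kappa_0^2$ and $\sn\le\rho_2$. This says nothing about the solution far from $Y$. In this section, $o(1)$ tends to $0$ with $\eps+\rho_2$.

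\begin{prop}\label{Lyap}
There is a constant $\Xi>0$ such that, for $\rho_2$ and $\eps$ small, the following holds in the tube for some bounded $C^1$ function $\cL(\tau)$.

$(i)$ If $L$ is the distance from $Y$ to the bubbles lying in $X\ge Y+R_0$, then
$$
\dot\cL\le-cW+Ce^{-\kappa L}.
$$

$(ii)$ We have $m\lesssim W^{1/2}$. On intervals of length at most one, $\int W\,d\tau\lesssim1$ and $\int m\,d\tau=o(1)$.

$(iii)$ For all $R'\ge1$,
$$
-Ce^{-aR'/2}-C_{R'}\,\eps W^{1/2}\le\cL+\sP(\kappa)-\Xi\,\Pi(\tau,Y+R')\le Ce^{-aR'}+C_{R'}W_0 .
$$
\end{prop}

\begin{proof}
The auxiliary functions below are fixed functions of $\kappa(X-Y)$. We compute at a time where $\kappa=1$ and $Y=0$. Other values only change the constants by bounded factors.

Let $R$ be large. Let $\alpha$ be a smooth function, equal to $\frac12$ for $X\le-R-20$, to $\frac34$ on $[-R,R]$ and to $-\frac12$ for $X\ge R+20$, monotone on the two remaining intervals, with $|\alpha'|\le\frac18$. Put
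$$
w=\exp\Big(2\int_0^X\alpha\Big),\qquad\chi_1=\int_{-\infty}^Xw,\qquad\Xi=\chi_1(+\infty),\qquad\chi=1+\chi_1 .
$$
Thus $w=e^{3X/2}$ on $[-R,R]$, while $w$ is comparable to $e^{-R/2}e^X$ for $X\le-R$ and to $e^{5R/2}e^{-X}$ for $X\ge R$. In Steps 1 to 3, constants do not depend on $R$ unless this is indicated, and $R$ is fixed before $\eps$ and $\rho_2$.

\emph{Step 1: the parameters.} We have $W_0\le\min(C,W)$ and, by \eqref{cubic}, $W_0\le\theta W+C_\theta\sn^2$. So either $W_0\le2\theta W$ or $W_0\le2C_\theta\rho_2^2$. It follows that
\begin{equation}\label{super}
W_0^{\,q}=o(1)W\qquad\text{for every }q>1 .
\end{equation}
We differentiate \eqref{orth}, using Proposition \ref{LW} for the first condition and Proposition \ref{Mor} with $\chi=\pm1$ for the second. Pairings of $A$ with smooth localized functions are $o(1)$, and $w\gtrsim e^{-3|X|/2}$. Hence
$$
m\lesssim\Big(\int wU^2\Big)^{1/2}+W_0+o(1)(m+W^{1/2}).
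$$
By \eqref{super}, this gives
\begin{equation}\label{mod}
m\le C\Big(\int wU^2\Big)^{1/2}+o(1)W^{1/2}.
\end{equation}

\emph{Step 2: the momentum.} The dependence of $\chi$ on $\tau$ adds $\cM[-\dot Yw+\dot\kappa Xw]$ to the derivative of $\cM[\chi]$. By H\"older's inequality, $\int\ang XQ\,\se\lesssim W_0^{3/4}$. So by \eqref{Mg}, \eqref{super} and \eqref{mod}, this term is $-\int wU^2+o(1)W$. We apply Proposition \ref{Mor} with $\theta=\frac1{16}$, note that $\alpha^2-\alpha'+\theta\le\frac34$, and use \eqref{cubic}. We get
\begin{equation}\label{st2}
\frac{d}{d\tau}\cM[\chi]\le-c\int w\,\se_1+C\int w\,\nu\,U^2+2\int(wQ-\chi Q')U^2+2\ang{A,\chi\cR}.
\end{equation}
For $X<0$ we have $\chi Q'\ge Q'>0$. This is the force mentioned in the introduction. We split the second integral in \eqref{st2} into three parts.
\begin{itemize}
\item For $X\le-R$ we have $w\nu\lesssim e^{-R/2}Q'$. So this part is absorbed by $-2\int\chi Q'U^2$ if $R$ is large, although $\nu$ need not be small there.
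\item For $-R\le X\le R_0$ we have $\nu=o(1)$.
\item For $X\ge R_0$ we have $\nu\le2\rho$ except at the bubbles, and these contribute at most $C_Re^{-L}$. The rest is absorbed by the first term, since $\rho$ is small.
\end{itemize}
Let $\vartheta=e^{-\min(|X|,R)/4}$. We have $wQ\lesssim w\vartheta$, as well as $\chi|Q'|\lesssim w\vartheta$ for $X>0$, and $\int\chi^2\ang X^2Q^2(w\vartheta)^{-1}\lesssim1$. Therefore
$$
|\ang{A,\chi\cR}|\lesssim m\Big(\int w\vartheta U^2\Big)^{1/2}+o(1)W,
$$
and \eqref{st2} and \eqref{mod} give
$$
\frac{d}{d\tau}\cM[\chi]\le-c\int w\,\se_1+C\int w\vartheta U^2+C_Re^{-L}.
$$
The second integral is absorbed by the first one outside an interval independent of $R$. On this interval we use the compactness of the injection of $H^1$ in $L^2$. We obtain finitely many functions $h^i\in C_0^\infty$, independent of $R$, such that
\begin{equation}\label{st2b}
\frac{d}{d\tau}\cM[\chi]\le-c\int w\,\se_1+\sum_i\ang{U,h^i}^2+C_Re^{-L}.
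\end{equation}
By \eqref{orth} and \eqref{mass}, $\ang{U,Q}$ and $\ang{U,Q'}$ are $o(1)W^{1/2}$. After adding to the $h^i$ multiples of $Q$ and $Q'$, we may thus assume that they satisfy the hypotheses of Lemma \ref{PW}.

\emph{Step 3: the linear correction.} Let $\pi_R=\pi_1(X/R)$, where $\pi_1\in C_0^\infty(-1,1)$ equals $1$ near the origin. With the notation of Lemma \ref{PW}, we put
$$
\mathcal N=\sum_i\int_0^{+\infty}\ang{A,\pi_Rh_s^i}^2\,ds,\qquad\text{so that}\quad0\le\mathcal N\le C_RW_0 .
$$
By Proposition \ref{LW}, \eqref{super} and \eqref{mod},
$$
\frac{d}{d\tau}\ang{A,\pi_Rh_s^i}=\partial_s\ang{A,\pi_Rh_s^i}+\ang{U,[\mathcal A^*,\pi_R]h_s^i}+\ang{\cR,(\pi_R-1)h_s^i}+o(1)e^{-cs}W^{1/2}.
$$
Here we used that $\ang{\cR,h_s^i}=0$. Since $w=e^{3X/2}$ on the support of $\pi_R$, we have $|\ang{A,\pi_Rh_s^i}|\lesssim e^{-cs}(\int w\,\se_1)^{1/2}$. By dominated convergence, the second and third terms therefore contribute at most $\omega_R\int w\,\se_1$ to $\dot{\mathcal N}$, where $\omega_R\to0$ as $R\to+\infty$. Integrating in $s$, we find
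$$
\dot{\mathcal N}\le-\sum_i\ang{U,h^i}^2+(\omega_R+o(1))\int w\,\se_1 .
$$
We now fix $R$ and set $\cL=\cM[\chi_1]-\sP(\kappa)+C_1\mathcal N$, where the constant $C_1\ge1$ takes care of the other values of $\kappa$. By \eqref{orth}, $\cL$ differs from $\cM[\chi]+C_1\mathcal N$ by a constant. So $(i)$ follows from \eqref{st2b}. Since $\cL$ is bounded, $(ii)$ follows from $(i)$, \eqref{mod} and \eqref{super}.

\emph{Step 4: proof of $(iii)$.} As $a\le\kappa/2$, we have $\chi_0(X-R')Q\lesssim e^{-aR'}Q^{1/2}$. Hence $\cM[\chi_0(\cdot-R')]=\Pi(\tau,R')+O(e^{-aR'})$. The function $g=\chi_1-\Xi\,\chi_0(\cdot-R')$ satisfies $g\ge-Ce^{-aR'/2}$. Both $g$ and $g'$ are bounded, and they are $O(e^{-aR'})$ for $|X|\ge2R'$. It remains to apply \eqref{Mg} to $g$.
\end{proof}

Let $h\in C_0^\infty$ and $A_h=\ang{A,h(\cdot-Y)}$. Proposition \ref{LW} and $(ii)$ show that, in the tube,
\begin{equation}\label{Ah}
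|A_h|+|\dot A_h|\le C_hW^{1/2}.
\end{equation}

\section{Extraction of the solitary waves}

We now consider a global solution. We write $o_\tau(1)$ for a quantity which tends to $0$ as $\tau\to+\infty$, the solution being fixed.

By \eqref{mono}, $\Pi$ converges to its infimum $\Pi_0$ as $\tau\to+\infty$, uniformly in the sector $\frac32V\tau\le Y\le\frac32V_*\tau$. By \eqref{drop}, there is no bubble in $2V\tau\le X\le V_*\tau$ for large $\tau$. We set $Y_0=3V\tau$. The following property then holds for $k=0$.

\medskip
\noindent$(H_k)$ \emph{There are parameters $(\kappa_j,Y_j)$, $1\le j\le k$, for each of which the solution is in the tube for large $\tau$. Each $\kappa_j$ has a limit, the corresponding function $W=W_j$ is integrable, and $Y_{j-1}-Y_j\to+\infty$. Moreover there are numbers $\Pi_1,\dots,\Pi_k$ such that, for $0\le j<k$,
\begin{equation}\label{gap}
\Pi(\tau,Y)\to\Pi_j\quad\text{when }\tau,\ Y_j(\tau)-Y\text{ and }Y-Y_{j+1}(\tau)\text{ tend to }+\infty,
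\end{equation}
and such that}
\begin{equation}\label{last}
\lim_{R'\to+\infty}\limsup_{\tau\to+\infty}|\Pi(\tau,Y_k(\tau)-R')-\Pi_k|=0 .
\end{equation}

\begin{prop}\label{ind}
For $\eps$ small, if $(H_k)$ holds, then either $(H_{k+1})$ holds, or \eqref{gap} holds for $j=k$ with $Y_{k+1}$ replaced by $\frac34\delta\tau$.
\end{prop}

The proof occupies the rest of this section.

\subsection{The front}
By \eqref{Ah}, the remainder $A$ tends weakly to $0$ near $Y_k$ when $k\ge1$. We can therefore choose a function $\ell(\tau)$, increasing to $+\infty$ as slowly as we wish, with two properties. First, for $\tau\ge\tau_0$ there is no bubble in $[Y_k-2\ell,Y_k-R_0]$. Second, $\Pi(\tau,Y)\to\Pi_k$ when $\tau$ and $Y_k-Y$ tend to $+\infty$ with $Y\ge\Gamma(\tau):=Y_k-\ell$. Call \emph{new} a bubble with $\tau\ge\tau_0$ and $X\le Y_k-R_0$. We define the front by
$$
Z(\tau)=\max\Big(\tfrac\delta2\tau,\ \sup\big\{X+\tfrac\delta2(\tau-s):\ (s,X)\text{ new bubble},\ s\le\tau\big\}\Big).
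$$
The function $Z-\frac\delta2\tau$ is nondecreasing. Since the asymptotic speed of $Y_k$ exceeds $\delta/2$, we have $Z\le Y_k-2\ell+1$ for large $\tau$.

\begin{lemm}\label{front}
For $Z(\tau)\le Y\le\Gamma(\tau)$,
\begin{equation}\label{fr1}
-o_\tau(1)\le\Pi(\tau,Y)-\Pi_k\le Ce^{-a(Y-Z(\tau))}+o_\tau(1).
\end{equation}
Moreover $Z(\tau+1)\le Z(\tau)+C$ for large $\tau$.
\end{lemm}

\begin{proof}
For the lower bound, follow the line of slope $4V$ forward in time until it meets $\Gamma$, and use \eqref{mono}. For the upper bound, follow the line of slope $\delta/4$ backward until it meets $\Gamma$, at a time $s_0$. This time tends to infinity with $\tau$, because $Y\ge\frac\delta2\tau$. At a time $s\in[s_0,\tau]$, the distance from the line to the new bubbles is at least $Y-Z(\tau)+\frac\delta4(\tau-s)$. Its distance to the other bubbles is at least $\ell(s_0)+c(s-s_0)-C$. We conclude by integrating \eqref{Pi2}.

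A new bubble $(\tau',X)$ with $\tau\le\tau'\le\tau+1$ and $X-Z(\tau)$ large would contradict \eqref{drop} and \eqref{fr1}. This proves the last statement.
\end{proof}

If $Z-\frac34\delta\tau$ is bounded above, then \eqref{fr1} gives the second alternative in Proposition \ref{ind}. \emph{We assume from now on that $Z-\frac34\delta\tau$ is not bounded above.}

\subsection{Emergence of a soliton}
Let $\rho_3$ be a constant, small with respect to $\rho_2$. We say that $(\tau,\kappa,Y)$ is \emph{good} if
$$
\tfrac23\delta\le\kappa^2\le\kappa_0^2,\qquad|Z(\tau)-Y|\le R_0,\qquad W_0\le\rho_3,
$$
where $W_0$ is computed at time $\tau$ with the parameters $(\kappa,Y)$.

In this paragraph and the next we argue by contradiction, with a sequence of solutions as above for which $\eps_n\to0$. For each of them the limit $\tau\to+\infty$ is taken first. We may therefore work at times $\tau_n$ so large that, on $[\tau_n-n,+\infty)$, the function $1/\ell$ and all the quantities $o_\tau(1)$ are at most $1/n$. We call such times \emph{late}.

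\begin{lemm}\label{emerge}
Let $\tau_n$ be late and let $X_n-Z(\tau_n)$ be bounded. Then any limit at $(\tau_n,X_n)$ is zero or a multi-soliton. If $\kappa_{\max}^2\ge\frac23\delta$ then, for infinitely many $n$, there is a good triple $(\tau,\kappa_{\max},Y)$ with $\tau>\tau_n$.
\end{lemm}

\begin{proof}
After translation, $Z(\tau)\le C+\frac\delta2\tau$ for $\tau\le0$, and $Z(\tau)\le C(1+\tau)$ for $\tau\ge0$ by Lemma \ref{front}. By \eqref{Mg} and \eqref{lim}, for $Y<Y'$,
$$
\Pi(\tau,Y)-\Pi(\tau,Y')\to\int\big(\chi_0(X-Y)-\chi_0(X-Y')\big)U_\infty^2\qquad\text{in }L^1_{\rm loc}(d\tau).
$$
We use \eqref{fr1} and let $Y'\to+\infty$. This gives $\int_{X\ge Y}U_\infty^2\le C_Te^{-a(Y-\delta\tau/2)}$ for $\tau\le T$. So Lemma \ref{rigid} applies with $v=\delta/2$.

Assume that $\kappa_{\max}^2\ge\frac23\delta$, and let $y(\tau)=\kappa_{\max}^2\tau+y^+$ be the asymptotic trajectory of the largest soliton. For $\tau\ge T_1$, the $H^{-2}(X-1,X+1)$ norm of $U_\infty$ is larger than $\rho$ at $X=y(\tau)$ and smaller than $\rho/2$ for $X\ge y(\tau)+R_0$. On $[0,T]$ the new bubbles lie in $X\le C(1+T)$, so that local convergence is enough to locate those which are beyond $y$. As $\kappa_{\max}^2>\delta/2$, we deduce that $y(T)\le Z(T)\le y(T)+R_0$ if $T$, and then $n$, are large. Finally, for the parameters $(\kappa_{\max},y(T))$,
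$$
W_0\lesssim\int Q\big((\bar U-Q)^2+\eps^2\bar\sd\big)+o(1).
$$
By \eqref{lim}, this is less than $\rho_3$ for almost every large $T$, along a subsequence.
\end{proof}

We deduce that, \emph{for $\eps$ small, there are good triples at arbitrarily large times}. Indeed, by our assumption on $Z$, there are new bubbles $(\tau,X)$, with $\tau$ arbitrarily large, such that $Z(s)\le X+1-\frac34\delta(\tau-s)$ for all $s\le\tau$. A limit at such points is not zero, and Lemma \ref{rigid} applies to it with $v=\frac34\delta$. So $\kappa_{\max}^2\ge\frac34\delta$, and Lemma \ref{emerge} applies.

\subsection{Persistence}
Let $(\tau_*,\kappa_*,Y_*)$ be good, with $\tau_*$ large. Starting from it, we define $(\kappa,Y)$ by \eqref{orth}, up to the first time $\tau_e\le+\infty$ at which
$$
\sn+|\kappa-\kappa_*|=\rho_2 .
$$

\begin{lemm}\label{pers}
On $[\tau_*,\tau_e]$ we have $Y\le Z\le Y+R_0+2$. Moreover, for $\tau_*\le\tau_1\le\tau_2\le\tau_e$,
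\begin{equation}\label{int}
\cL(\tau_2)+c\int_{\tau_1}^{\tau_2}W\,d\tau\le\cL(\tau_1)+o_{\tau_1}(1).
\end{equation}
\end{lemm}

\begin{proof}
The point $(\tau,Y(\tau))$ is a bubble. It is new at time $\tau_*$, and by continuity it remains so. Hence $Y\le Z$. Assume that $Z\le Y+R_0+2$ at some time. By Lemma \ref{front}, during the next unit of time all new bubbles lie in $X\le Y+C$. Since $\sn\le\rho_2$, they lie in fact in $X<Y+R_0$, if $\rho_2$ is small. By Proposition \ref{Lyap} $(ii)$, $Y(\tau)-Y(s)\ge\frac\delta2(\tau-s)-1$ for $s\le\tau$. So the bound on $Z$ propagates.

Proposition \ref{Lyap} $(i)$ therefore holds with $L=Y_k-Y\ge2\ell$. If $k=0$, then $L\ge V\tau$ and \eqref{int} follows. Let $k\ge1$. Here $L$ may grow very slowly, because the two speeds may have the same limit. Since $Y$ is a bubble at distance $L$ from $Y_k$, we have $e^{-\kappa_kL}\lesssim W_k$, which is integrable. Consider
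$$
\Psi=\frac{e^{-\kappa L}-e^{-\kappa_kL}}{v_{\kappa_k}-v_\kappa}\ge0,
$$
which is a smooth function of $(\kappa,\kappa_k,L)$. As $\dot L=v_{\kappa_k}-v_\kappa+O(m+m_k)$, we have
\begin{align*}
\dot\Psi&=-\kappa e^{-\kappa L}+\kappa_ke^{-\kappa_kL}+O\big((m+m_k)L^2(e^{-\kappa L}+e^{-\kappa_kL})\big)\\
&\le-\tfrac12\kappa e^{-\kappa L}+CW_k+o_\tau(1)W .
\end{align*}
We obtain \eqref{int} by integrating the derivative of $\cL+C\Psi$.
\end{proof}

We claim that, \emph{for $\eps$ small, there are good triples at arbitrarily large times for which $\tau_e=+\infty$}. Otherwise, consider a sequence of counterexamples. For each $n$, choose a late good triple such that $\kappa\le\kappa_*+1/n$ for all later good triples. We may assume that $\kappa_*$ and $\kappa(\tau_e)$ converge, to $\kappa_*^\infty$ and $\kappa_e^\infty$.

We first show that $\kappa_e^\infty\le\kappa_*^\infty$. By Lemmas \ref{emerge} and \ref{pers}, a limit at $(\tau_e,Y(\tau_e))$ is a multi-soliton. The second condition in \eqref{orth} passes to the limit, so $\kappa_{\max}\ge\kappa_e^\infty$ by \eqref{Ray}. If $\kappa_{\max}$ were larger than $\kappa_*^\infty$, Lemma \ref{emerge} would produce good triples which contradict the choice of $\kappa_*$.

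Next, if $\tau_e-\tau_*\ge\eps$, Proposition \ref{Lyap} $(ii)$ gives a time $\tau'\in[\tau_e-\eps,\tau_e]$ at which $W\lesssim1/\eps$. We combine \eqref{int} on $[\tau_*,\tau']$ with Proposition \ref{Lyap} $(iii)$ at both ends, and with \eqref{fr1}. For every $R'$ we get, as $n\to\infty$,
$$
c\int_{\tau_*}^{\tau'}W\,d\tau+\sP(\kappa_*)-\sP(\kappa(\tau'))\le Ce^{-aR'/2}+C_{R'}\,\rho_3^{1/2}+o(1).
$$
If $\tau_e-\tau_*<\eps$, the same inequality holds with $\tau'=\tau_*$. Between $\tau'$ and $\tau_e$, both $\kappa$ and $A_h$ vary by $O(\eps^{1/2})$, by Proposition \ref{Lyap} $(ii)$ and \eqref{Ah}. Since $\kappa_e^\infty\le\kappa_*^\infty$, it follows that
$$
\limsup_{n\to\infty}\Big(\int_{\tau_*}^{\tau'}W\,d\tau+|\kappa(\tau_e)-\kappa_*|\Big)\le\omega(\rho_3),
$$
where $\omega$ tends to $0$ at the origin. By \eqref{Ah} again, $\limsup A_h(\tau_e)^2\le C_h(\rho_3+\omega(\rho_3))$ for each $h$. So, if $\rho_3$ was chosen small enough, $\sn+|\kappa-\kappa_*|<\rho_2$ at time $\tau_e$ for large $n$. This contradiction proves the claim.

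\subsection{End of the proof of Proposition \ref{ind}}
Take a good triple with $\tau_*$ large and $\tau_e=+\infty$, and set $(\kappa_{k+1},Y_{k+1})=(\kappa,Y)$. By \eqref{int}, $W$ is integrable and $\cL$ has a limit. By Proposition \ref{Lyap} $(iii)$ and \eqref{fr1}, $\sP(\kappa)\to\Xi\,\Pi_k-\lim\cL$ along any sequence of times on which $W\to0$. Such times can be found in every unit interval, and the oscillation of $\kappa$ on unit intervals tends to $0$. So $\kappa$ has a limit $\kappa^\infty$. Property \eqref{gap} for $j=k$ follows from \eqref{fr1} and the choice of $\ell$.

Along times where $W\to0$, the difference $\Pi(\tau,Y-R')-\Pi(\tau,Y+R')$ converges to its value on the solitary wave, which is $\sP(\kappa^\infty)+O(e^{-aR'})$. This gives \eqref{last} along these times, with $\Pi_{k+1}=\Pi_k+\sP(\kappa^\infty)$. For the other times we use \eqref{mono}, forward and backward, along segments of slope $V$ and of duration at most one. This proves $(H_{k+1})$. \qed

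\section{Back to the original variables}

We now prove Theorem \ref{T2}. We take $\eps=E^{1/3}$ and apply the previous sections with $\min(1,\delta/\gamma)$ in place of $\delta$. With this new value of $\delta$, the half cone $\mathcal C_t\cap\{x\ge0\}$ is contained in $\delta\tau\le X\le V_*\tau$.

Each $Y_j$ is a bubble, so that $\int_{Y_j-1}^{Y_j+1}\bar\se\gtrsim\rho^2$. By \eqref{mass}, the induction of Proposition \ref{ind} stops at some $k$. We set $x_j=t-Y_j/\eps$ and $c_j=c(\eps\lim\kappa_j)$. Since $m_j\in L^2(d\tau)$, the function $x_j$ is uniformly continuous and $x_j/t\to c_j$. The waves with negative speeds are obtained by reflection. Their contribution to the region $x\ge-1$ decays exponentially in time.

Let $x_0\ge0$. Consider the part of the line $x=x_0$, of slope $V_*$, on which $\tau\ge T$ and $X\ge\frac78\delta\tau$. Given $R'$, remove from it, for each $1\le j\le k$, the interval between its first entrance into the strip $|X-Y_j|\le R'$ and its last exit. The length of these intervals is at most $C_{R'}$. Near them, the integral of $\cE[r,\varphi]$ tends to $0$ as $T\to+\infty$, because $W_j$ is integrable, $\kappa_j$ converges and the other waves move away.

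Both ends of each remaining piece lie in the same gap, at distance at least $R'$ from the solitary waves. For the last piece, the final value of $\Pi$ is $\Pi_0$. By \eqref{gap}, the decrease of $\Pi$ along these pieces tends to $0$ when $T$, and then $R'$, tend to infinity. By \eqref{Pi}, this decrease controls the integral of $\cE[\eta,\phi]$ near the line. The solitary waves themselves contribute $O(e^{-aR'})$ there. All these bounds are uniform in $x_0$. This proves \eqref{main}, in a cone slightly larger than $\mathcal C_t$.

The first limit in \eqref{main2} follows by summing \eqref{main} over $O(T)$ values of $x_0$. For the second one, let $h\in C_0^\infty(\xR)$. Since $\eta_t=-\partial_x\int_{-1}^\eta\phi_x\,dy$, the functions $t\mapsto\int r(t,x)h(x-x_0)\,dx$ are uniformly equicontinuous. By \eqref{main} they tend to $0$, uniformly for $x_0\in\mathcal C_t$. On unit intervals $I$ the energy bounds $r$ in $W^{1,1}(I)$, which embeds compactly in $L^q(I)$. Hence $\|r(t)\|_{L^q(I)}\to0$, uniformly for $I$ meeting $\mathcal C_t$. We conclude by covering $\mathcal C_t$ with disjoint unit intervals and writing
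$$
\|r\|_{L^q(\mathcal C_t)}^q\le\sup_I\|r\|_{L^q(I)}^{q-2}\sum_I\|r\|_{L^\infty(I)}^2,
$$
where the last sum is bounded in terms of the energy. This completes the proof of Theorem \ref{T2}. \qed

\section{Appendix}

\subsection{Proof of Lemma \ref{sol}}
We use the implicit function theorem, as Beale \cite{Be} did for gravity waves. In the moving frame, we seek a conformal map $z=x+i(y+1)$ from the strip $0<\IM\omega<1$ onto the fluid, real on the real axis, the complex potential being $-c\omega$. Let $1+f(\omega)=\IM z(\omega+i)$ for real $\omega$, and let $\mathcal C=D\coth D$. Then $z'=1+\frac{D}{\sinh D}f$ and $z'(\cdot+i)=1+\mathcal Cf+if'$. With $\mathcal J=(1+\mathcal Cf)^2+f'^2$, Bernoulli's condition reads
$$
\frac{c^2}2(\mathcal J^{-1}-1)+f=\beta\mathcal J^{-3/2}\big((1+\mathcal Cf)f''-f'\,\mathcal Cf'\big).
$$
The symbol of the linear part is $1+\beta k^2-c^2k\coth k$. By the choice of $c$ it factors as $(k^2+\mu^2)\,\mathfrak n(k,\mu^2)$. For real $k$, the function $\mathfrak n(k,0)$ is positive, equals $2\gamma$ at $0$ and tends to $\beta$ at infinity. So $1/\mathfrak n$ is a holomorphic symbol of order $0$ in a fixed strip. The main nonlinear term on the left-hand side is $\frac32c^2(\mathcal Cf)^2$. Setting $f=-\frac43\gamma\mu^2P(\mu\omega)$, we obtain an equation of the form
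$$
(1-\partial_\xi^2)P=P^2+\mathcal F(\mu,P).
$$

Let $\mathcal X^j_l$ be the space of even functions, holomorphic in $|\IM\xi|<1$ and real on $\xR$, such that $\cosh(3\xi/4)^lP$ is bounded in $H^j$ on horizontal lines. The multipliers $\mathcal C(\mu D)-1$ and $2\gamma/\mathfrak n(\mu D,\mu^2)-1$ are $O(\mu)$ from $H^1$ to $L^2$, and all the other nonlinear terms carry a factor $\mu^2$. Hence $\mathcal F$ maps bounded sets of $\mathcal X^2_1$ into $\mathcal X^0_2$. It is $C^1$ for $\mu>0$, and $\mathcal F$, $\partial_P\mathcal F$, $\mu\partial_\mu\mathcal F$ are $O(\mu)$.

The operator $1-\partial_\xi^2-2Q_1$ is an isomorphism from $\mathcal X^2_1$ onto $\mathcal X^0_1$, since it has index $0$ and $Q_1'$ is odd. We get a solution $P=Q_1+O(\mu)$ in $\mathcal X^2_1$, with $\partial_\mu P$ bounded. Moreover
$$
P-Q_1=\tfrac12e^{-|\cdot|}*\big(P^2-Q_1^2+\mathcal F\big)=O(\mu e^{-|\xi|}).
$$
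Finally $\Phi_x-i\Phi_y=c(1-1/z')$, and $\zeta$ equals $f(\omega)$ at the point $\frac12(z(\omega+i)+z(\omega-i))$. In the scaled variable, both changes of variables are holomorphic and of the form $\xi+O(\mu^2)$. The lemma follows. \qed

\subsection{Proof of Lemma \ref{rigid}}
Let $q=-U/3$, so that $q$ and $e^{bX}q$ belong to $L^2$. The equation $-f''+qf=k^2f$ has a Jost solution $f(X,k)\sim e^{ikX}$ at $+\infty$, which is holomorphic in $\IM k>-b/2$. For $0<\IM k<b/2$ and $\RE k\ne0$ there is a unique number $\varrho(k)$ such that $f(\cdot,-k)+\varrho(k)f(\cdot,k)\in L^2(-\infty,0)$. The diagonal Green function of $-\partial_X^2+q-k^2$ is then $g/(-2ik)$, where
\begin{equation}\label{green}
g(X,k)=f(X,k)\big(f(X,-k)+\varrho(k)f(X,k)\big).
\end{equation}
Both $f$ and the Green function are continuous under weak convergence of $q$ and $e^{bX}q$ in $L^2$. So is $\varrho(k)$, which is therefore bounded on bounded sets of such potentials, for each fixed $k$.

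For solutions with data in $C_0^\infty$, the function $\varrho$ is the continuation of the reflection coefficient, so that $e^{-8ik^3\tau}\varrho(k,\tau)$ is constant \cite{GGKM}. This extends to $U$ by approximation. Indeed, let $U_1$ be such a solution. By \cite{Ka}, $e^{bX}U_1$ stays in $L^2$ for later times. The function $z=e^{bX}(U-U_1)$ solves
$$
\partial_\tau z+(\partial_X-b)^3z=-(\partial_X-b)\big((U+U_1)z\big),
$$
and $(\partial_X-b)e^{-\tau(\partial_X-b)^3}$ is $O(\tau^{-3/4})$ from $L^1$ to $L^2$ for bounded $\tau>0$. By Gronwall's lemma, $\|z\|_{L^2}$ is controlled by its initial value. The same estimate gives uniqueness in our class.

The coefficient $\varrho(k)$ of the translate $U(\tau,\cdot+v\tau)$ is thus $e^{(8ik^3+2ikv)\tau}\varrho(k,0)$. By hypothesis it is bounded as $\tau\to-\infty$, whereas the exponential blows up when $\RE k>\IM k$. Hence $\varrho\equiv0$.

By \eqref{green}, $g$ is now an even holomorphic function of $k$ in the strip $|\IM k|<b/2$. So the eigenvalues $-k_j^2$ satisfy $k_j\ge b/2$, and they are finite in number. Furthermore $g$ extends to an even meromorphic function on $\xC$. It tends to $1$ at infinity, by the Volterra series for $f$ in the strip and by the Born series outside. If $\psi_j$ are the normalized eigenfunctions, Liouville's theorem gives
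$$
g=1-\sum_j\frac{2k_j\psi_j^2}{k^2+k_j^2}.
$$
Letting $k\to\infty$ in the identity $g'''=4(q-k^2)g'+2q'g$, we find $q=-4\sum_jk_j\psi_j^2$. Thus $q$ is smooth, exponentially decaying and reflectionless, and $U$ is zero or a multi-soliton. The lower bound on the speeds follows from the hypothesis as $\tau\to-\infty$. \qed

\end{document}
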